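\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,theorem,latexsym}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{theo}{Theorem}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{con}[thm]{Conjecture}
\newtheorem{defi}{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}

\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\sh}{\mathsf{sh}}
\newcommand{\Sh}{\mathsf{Sh}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bK}{\mathbb{K}}

\begin{document}

\title{Deformations of generically large fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section{Introduction}

Koll\'ar \cite{Ko93,Ko95} and Campana \cite{Ca94} singled out the
following class of manifolds in their work on universal coverings.

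\begin{defi}
A compact K\"ahler manifold $X$ has a {\em generically large
fundamental group} if $\op{im}[\pi_1(\op{res}(Z))\to\pi_1(X)]$ is
infinite for every irreducible subvariety $Z$ of positive dimension
through a very general point of $X$.
\end{defi}

\noindent
Here $\op{res}(Z)$ is a resolution of singularities, and {\em very
general} means outside a countable union of proper closed analytic
subsets. We will also work with quotients of the fundamental group.

\begin{defi}
Let $\Gamma$ be a quotient of $\pi_1(X)$. For an irreducible subvariety
$Z\subset X$ let $\Gamma_Z$ be the image of $\pi_1(\op{res}(Z))$ in
$\Gamma$. We call $Z$ {\em $\Gamma$-small} if $\Gamma_Z$ is finite.
\end{defi}

\noindent
The maximal $\Gamma$-small subvarieties through very general points are
the fibers of a meromorphic map, the Shafarevich map of $(X,\Gamma)$.
The dimension of its base is denoted by $\gamma d(X,\Gamma)$, or by
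$\gamma d(X)$ when $\Gamma=\pi_1(X)$. Thus $\pi_1(X)$ is generically
large exactly when $\gamma d(X)=\dim X$.

De Oliveira, Katzarkov and Ramachandran \cite[Theorem~4]{dOKR} proved
that this property survives small K\"ahler deformations of a surface
with infinite Malcev covering. (Their definition allows at most
countably many small subvarieties, which for surfaces is the same
condition.) They conjectured the analogous statement in every dimension
when $\pi_1(X)$ has an infinite linear representation
\cite[Conjecture~1.1]{dOKR}. Claudon \cite{Cl} settled the case of
surfaces, and that of threefolds under an abelianity conjecture for
orbifold surfaces. Deng, Mese and Wang \cite{DMW} treated projective
families whose central fiber has a generically large complex linear
representation. They also state the conjecture with no hypothesis on the
group; see \cite{De} for a survey. In this paper we prove this general
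form for all compact K\"ahler manifolds.

The proof rests on three theorems, for which we need some notation. A
{\em K\"ahler family} is a proper holomorphic submersion $f:\cX\to S$ of
connected complex manifolds whose fibers $X_t$ are connected and
K\"ahler. The total space need not be K\"ahler. The family is {\em
metrized} if $S$ is a ball and we are given K\"ahler forms $\omega_t$ on
the $X_t$ depending smoothly on $t$. By the Kodaira--Spencer stability
theorem every K\"ahler family can be metrized locally on $S$. Over a
ball we identify the fundamental group and the cohomology of $X_t$ with
those of $\cX$. For $Z\subset X_t$ we put
$\deg Z=\int_Z\omega_t^{\dim Z}$.

For a normal subgroup $P\subset\Gamma$ we write
$\sh^P:X\dashrightarrow\Sh^P(X)$ for the Shafarevich map of
$(X,\Gamma/P)$. A quotient $\Gamma$ of $\pi_1(X)$ is {\em admissible} if
one of the following holds:
\begin{description}
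\item[(a)] every finite dimensional complex representation of $\pi_1(X)$
factors through $\Gamma$;
\item[(b)] $\Gamma$ has no infinite virtually polycyclic normal subgroup.
\end{description}
The group $\pi_1(X)$ itself satisfies (a). So does its image in the
profinite completion, since finitely generated linear groups are
residually finite.

The first theorem says that, modulo a polycyclic group, a Shafarevich map
is defined by tensors of bounded order.

\begin{theo}\label{theo-structure}
There are positive integers $r(1),r(2),\dots$ with the following
property. Let $X$ be a compact K\"ahler manifold and $\Gamma$ any
quotient of $\pi_1(X)$. Then $\Gamma$ has a virtually polycyclic normal
subgroup $P$ such that, with $m=\dim\Sh^P(X)$, either $m=0$, or $\sh^P$
is bimeromorphically equivalent to the map defined by a space of
holomorphic sections of $(\Omega^m_X)^{\otimes r(m)}$ spanning a subsheaf
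of rank one.
\end{theo}

\noindent
The second is a volume estimate. It excludes the main danger, namely
covering families of small subvarieties whose degrees grow as $t$
approaches a given point.

\begin{theo}\label{theo-volume}
Let $f:\cX\to S$ be a metrized K\"ahler family, $\Gamma$ an admissible
quotient of $\pi_1(\cX)$, and $S_0\subset S$ a compact set. There is a
constant $V$ such that, for all $t\in S_0$, the general fiber of the
Shafarevich map of $(X_t,\Gamma)$ has degree at most $V$.
\end{theo}

\noindent
The third is topological, and is close in spirit to
\cite[Theorem~3]{dOKR}.

\begin{theo}\label{theo-topological}
Let $f:\cX\to S$ be a metrized K\"ahler family, $\Gamma$ any quotient of
$\pi_1(\cX)$, and $S_0\subset S$ a compact set. Fix $k\ge1$ and $V>0$.
There is a closed analytic subset $W_k\subset\cX$ such that:
\begin{itemize}
\item $W_k$ is a union of $k$-dimensional $\Gamma$-small subvarieties of
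fibers of $f$;
\item $W_k$ contains every $k$-dimensional $\Gamma$-small submanifold of
$X_t$, $t\in S_0$, of degree at most $V$.
\end{itemize}
\end{theo}

\noindent
Together they give our main result.

\begin{theo}\label{theo-main}
Let $f:\cX\to S$ be a K\"ahler family. For every integer $j$ the set
\[
\{t\in S \mid \gamma d(X_t)\le j\}
\]
is a closed analytic subset of $S$. If $S$ is a ball, the same is true
with $\gamma d(X_t,\Gamma)$ in place of $\gamma d(X_t)$, for every
admissible quotient $\Gamma$.
\end{theo}

\begin{cor}\label{cor-open}
If a compact K\"ahler manifold has a generically large fundamental group,
then so does every sufficiently small deformation of it. The same holds
for the algebraic fundamental group.
\end{cor}

\noindent
Theorem~\ref{theo-structure}, and with it Theorems~\ref{theo-volume} and
\ref{theo-main} and Corollary~\ref{cor-open}, uses Campana's abelianity
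conjecture, proved in the recent preprint \cite{OA1}. This is the only
unpublished result on which we rely, and we use only its statement
(Theorem~\ref{thm-abelian} below). The link between abelianity and
openness goes back to Claudon's treatment of threefolds \cite{Cl}.

Theorem~\ref{theo-main} shows that $\gamma d(X_t)$ is constant outside a
proper closed analytic subset of $S$, on which it can only drop. That
subset is expected to be empty:

\begin{con}[Campana--Claudon, see \cite{Cl}]
The function $t\mapsto\gamma d(X_t)$ is constant in a K\"ahler family.
\end{con}

\noindent
We do not prove this. Nor do we prove Conjectures~1.2 and 1.3 of
\cite{dOKR}, which concern subvarieties in special position.

Section two contains the proofs of Theorems~\ref{theo-structure} and
\ref{theo-topological}, a B\'ezout inequality, and a fact from Hodge
theory. In section three we deduce Theorems~\ref{theo-volume} and
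\ref{theo-main}, and show that Theorem~\ref{theo-main} fails for
arbitrary quotients $\Gamma$.

\section{Tools}

Manifolds are connected. A {\em fibration} is a dominant meromorphic map
of irreducible compact complex spaces with irreducible general fiber. It
is {\em almost holomorphic} if it restricts to a proper holomorphic map
between dense Zariski open sets. The following standard facts will be
used without comment.
\begin{itemize}
\item Bimeromorphic compact manifolds have the same fundamental group.
\item If $B$ is a proper closed analytic subset of a manifold $M$, then
$\pi_1(M\setminus B)\to\pi_1(M)$ is onto. Its kernel is normally
generated by the meridians of the divisorial components of $B$.
\item If $G$ is a general fiber of a fibration of $X$, then $\Gamma_G$ is
normal in $\Gamma$ and independent of $G$. We call it the {\em fiber
group}.
\item Subgroups, quotients and extensions of virtually polycyclic groups
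are virtually polycyclic.
\end{itemize}

\subsection{The Shafarevich map modulo a polycyclic group}

We begin with the results we quote. Write $\Gamma'\lesssim P$ if
$\Gamma'\cap P$ has finite index in $\Gamma'$.

\begin{thm}[\cite{Ca94,Ko93}]\label{thm-sh}
Let $X$ be a compact K\"ahler manifold, $\Gamma$ a quotient of
$\pi_1(X)$, and $P\subset\Gamma$ a normal subgroup. There is an almost
holomorphic fibration $\sh^P:X\dashrightarrow\Sh^P(X)$ whose general
fiber $G$ satisfies $\Gamma_G\lesssim P$. For very general $x\in X$,
every irreducible subvariety $Z\ni x$ with $\Gamma_Z\lesssim P$ lies in
the fiber through $x$.
\end{thm}

\noindent
In particular $\sh^P$ does not change if we replace $P$ by the fiber
group $\Gamma_G$.

A compact K\"ahler manifold $Z$ is {\em special} if for no $p>0$ does
$\Omega^p_Z$ contain a line bundle of Iitaka dimension $p$. Complex tori
are special.

\begin{thm}[{\cite[Theorems 2.26, 3.3, 5.8]{Ca04}}]\label{thm-core}
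Every compact K\"ahler manifold $Z$ has an almost holomorphic fibration
$c:Z\dashrightarrow C$, its core, with the following properties. The very
general fiber is special, and $c$ contracts every special submanifold
through a very general point. If $p=\dim C>0$, then the saturation of
$c^*K_C$ in $\Omega^p_Z$ has Iitaka dimension $p$. In particular $C$ is
Moishezon.
\end{thm}

\begin{thm}[{\cite[Theorem 1.1]{OA1}}]\label{thm-abelian}
The fundamental group of a special compact K\"ahler manifold is virtually
abelian.
\end{thm}

\begin{thm}[{\cite[Theorem 1.3]{HMX}}]\label{thm-hmx}
For each $m\geq 1$ there is an integer $r(m)>0$ with the following
property. Let $Y$ be a projective manifold of dimension $m$, let
$\sum D_i$ be a simple normal crossing divisor, and let
$\Delta=\sum(1-1/r_i)D_i$ with integers $r_i\ge1$. If $K_Y+\Delta$ is
big, then $|\lfloor r(m)(K_Y+\Delta)\rfloor|$ defines a birational map.
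\end{thm}

Theorem~\ref{thm-abelian} is about manifolds, whereas the base of a
Shafarevich map is an orbifold. The next claim replaces the orbifold by a
manifold fibered in abelian varieties. Its first step is the Bertini
construction of Kresch and Vistoli \cite{KV}. A passage from a particular
class of orbifolds to special manifolds is also made in \cite{OA2}.

Let $Y$ be a projective manifold of dimension $m\ge1$, let $D=\sum D_i$
be a simple normal crossing divisor, and put $Y^0=Y\setminus D$. Let
$\rho:\pi_1(Y^0)\to\Lambda$ be a homomorphism under which the meridian of
$D_i$ has finite order $r_i$. Put $\Delta=\sum(1-1/r_i)D_i$.

\begin{claim}\label{claim-picard}
There are a projective manifold $Z$, a morphism $\varpi:Z\to Y$, and a
dense Zariski open set $Y^1\subset Y^0$ over which $\varpi$ is smooth
with abelian varieties as fibers, such that:
\begin{description}
\item[(i)] $\rho\circ\varpi_*:\pi_1(\varpi^{-1}Y^1)\to\Lambda$ factors
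through $\pi_1(Z)$;
\item[(ii)] if $\sigma$ is a nonzero rational section of $aK_Y$, $a>0$,
and $\varpi^*\sigma$ is a holomorphic section of
$(\Omega^m_Z)^{\otimes a}$, then $\op{div}\sigma+a\Delta\ge0$.
\end{description}
\end{claim}
{\bf Proof.} We first construct a family of curves with properties (i)
and (ii). Let $\mathcal Y$ be the orbifold whose charts are obtained from
those of $Y$ by extracting an $r_i$-th root of the equation of each
$D_i$. Let $\mathbb P\to\mathcal Y$ be the bundle of lines in
$(T_{\mathcal Y}\oplus\mathcal O)^{\oplus(m+2)}$, and let $N$ be its
fiber dimension. A power of $\mathcal O_{\mathbb P}(1)$ descends to the
underlying space of $\mathbb P$ and is ample over $Y$, so this space is a
normal projective variety. A nontrivial element of an isotropy group of
$\mathcal Y$ acts nontrivially on the tangent space and trivially on
$\mathcal O$. Each of its eigenspaces therefore has codimension at least
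$m+2$. Hence the set $\Xi\subset\mathbb P$ of points with nontrivial
isotropy has dimension at most $N-2$.

Let $M$ be the intersection of $N-1$ general hypersurfaces of large
degree in this projective variety. It misses $\Xi$, and by Bertini's
theorem it is a projective manifold of dimension $m+1$. The general fiber
of $p:M\to Y$ is a smooth connected curve of positive genus. Locally on
$M$ the map $p$ lifts to a map $\tilde p$ into a chart of $\mathcal Y$.
The lift fails to be a submersion where the $(N-1)\times N$ matrix of
derivatives of the equations along the fibers of $\mathbb P$ drops rank.
This is a condition of codimension two on first jets, so for general
equations it holds in codimension at least two in $M$.

The existence of the lifts shows that $p^*D_i$ is divisible by $r_i$. A
meridian of a component of $p^{-1}(D)$ therefore maps to a product of
commuting meridians of the $D_i$, with exponents divisible by $r_i$. It
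is killed by $\rho$. So $\pi_1(p^{-1}Y^0)\to\Lambda$ factors through
$\pi_1(M)$.

Suppose that $p^*\sigma$ is holomorphic, and let $E\subset Y$ be a prime
divisor. Put $r_E=r_i$ if $E=D_i$, and $r_E=1$ otherwise. At a general
point of $p^{-1}(E)$ the map $\tilde p$ is a submersion. Hence the
pullback of $\sigma$ to the chart has no pole above $E$, that is,
$r_E\op{ord}_E\sigma+a(r_E-1)\ge0$. Thus $\op{div}\sigma+a\Delta\ge0$.

Now let $Y^1\subset Y^0$ be a dense Zariski open set over which $p$ is
smooth. Let $Z^1\to Y^1$ be the degree one component of the relative
Picard scheme of $p$. It is smooth and projective over $Y^1$, with
abelian varieties as fibers. Let $\varpi:Z\to Y$ be a smooth projective
compactification. The Abel map is a rational map $M\dashrightarrow Z$
over $Y$, defined outside codimension two. If $\varpi^*\sigma$ is
holomorphic then so is $p^*\sigma$, and (ii) follows.

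To prove (i), let $\delta:\bD\to Z$ be a small holomorphic disk with
$\delta(\bD^*)\subset Z^1$. Let $\lambda\in\Lambda$ be the image of its
boundary. We must show that $\lambda=1$. Let $\bK$ be the field of
convergent Laurent series in $z$, and let $M_{\bK}$ be the curve obtained
from $p$ by the base change $\varpi\circ\delta$. Then $\delta$ is a
$\bK$-point of $\op{Pic}^1_{M_{\bK}/\bK}$. The field $\bK$ is henselian
with residue field $\mathbb C$, so its Brauer group vanishes. Hence this
point comes from a divisor of degree one on $M_{\bK}$
\cite[\S8.1, Proposition~4]{BLR}. So $M_{\bK}$ has closed points whose
degrees $e_1,\dots,e_l$ have greatest common divisor one.

By Puiseux's theorem the residue fields of these points are the fields
$\bK(z^{1/e_j})$. As $M$ is proper, we obtain holomorphic germs
$\delta_j:(\bD,0)\to M$ with $p\delta_j(z)=\varpi\delta(z^{e_j})$. The
boundary of $\delta_j$ is contractible in $M$, so $\lambda^{e_j}=1$ for
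all $j$. Therefore $\lambda=1$. \hfill$\Box$

\bigskip

\noindent
For linear groups, a description of the Shafarevich variety in terms of a
base of general type is given in \cite{CCE}. As in \cite{OA1}, we put on
the base the orbifold structure given by the orders of the meridians.

\medskip

\noindent
{\bf Proof of Theorem~\ref{theo-structure}.} Among the virtually
polycyclic normal subgroups of $\Gamma$ choose one, $P$, for which
$m=\dim\Sh^P(X)$ is minimal. Put $q=\sh^P$. We may assume that $m>0$ and
that $P$ is the fiber group of $q$. Minimality has the following
consequence:
\begin{description}
\item[$(*)$] If a fibration $q'$ of $X$ has virtually polycyclic fiber
group, then $q$ factors through $q'$.
\end{description}
Indeed, let $P'$ be that fiber group. Then $PP'$ is normal and virtually
polycyclic. By Theorem~\ref{thm-sh}, the fiber of $\sh^{PP'}$ through a
very general point contains those of $q$ and of $q'$. By minimality it
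equals the fiber of $q$.

\medskip

\noindent
{\bf Step 1: a model of the base.} By Theorems~\ref{thm-core} and
\ref{thm-abelian}, $(*)$ applies to the core of $X$. So $\Sh^P(X)$ is
Moishezon, and we may replace it by a projective manifold $Y$. After
blowing up $Y$ so as to flatten $q$ \cite{Hi}, every prime divisor of $X$
has image of dimension at least $m-1$. This persists under further
blow-ups of $Y$. We may therefore also assume that $q$ restricts to a
proper submersion $X^0\to Y^0=Y\setminus D$, where $X^0\subset X$ is
Zariski open and $D=\sum D_i$ has simple normal crossings.

Since $P$ is the fiber group, $\pi_1(X^0)\to\Gamma/P$ descends to
$\rho:\pi_1(Y^0)\to\Lambda:=\Gamma/P$. Take a smooth model of $X$ on
which $q$ is holomorphic. Let $B$ be a prime divisor of this model that
dominates $D_i$ and has multiplicity $e$ in $q^*D_i$. Such a $B$ exists
for each $i$. Its meridian is trivial in $\Gamma$, and maps to the $e$-th
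power of the meridian of $D_i$. So the latter has finite order $r_i$ in
$\Lambda$, and $r_i$ divides $e$. Put $\Delta=\sum(1-1/r_i)D_i$.

\medskip

\noindent
{\bf Step 2: $K_Y+\Delta$ is big.} Take $\varpi:Z\to Y$ from
Claim~\ref{claim-picard}, and let $c:Z\dashrightarrow C$ be the core of
$Z$. The general fibers of $\varpi$ are special, so $c=h\circ\varpi$ for
a fibration $h:Y\dashrightarrow C$. Shrink $Y^1$ so that $h$ is defined
and smooth on it, and let $F\subset Y^1$ be a very general fiber of $h$.

The set $\varpi^{-1}(F)$ is Zariski open in a special fiber $Z_F$ of $c$,
and it is a bundle over $F$ with connected fibers. By (i),
$\rho(\pi_1(F))$ is a quotient of $\pi_1(Z_F)$. It is therefore finitely
generated and, by Theorem~\ref{thm-abelian}, virtually abelian. On the
other hand $q^{-1}(F)\subset X^0$ is Zariski open in a fiber of
$h\circ q$. So the fiber group of $h\circ q$ has image $\rho(\pi_1(F))$
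in $\Gamma/P$, and is virtually polycyclic. By $(*)$ we get
$\dim C\ge m$. Thus $h$ is birational and $\varpi$ is the core of $Z$.

By Theorem~\ref{thm-core}, the saturation $L$ of $\varpi^*K_Y$ in
$\Omega^m_Z$ has Iitaka dimension $m$. Over $Y^1$ we have
$L=\varpi^*K_Y$, so every section of $L^{\otimes a}$ is the pullback of a
rational section of $aK_Y$. By (ii),
\[
H^0(Z,L^{\otimes a})\subset H^0(Y,\lfloor a(K_Y+\Delta)\rfloor)
\qquad\text{for all } a>0 .
\]
Hence $K_Y+\Delta$ is big.

\medskip

\noindent
{\bf Step 3: pulling back to $X$.} Put $r=r(m)$. By
Theorem~\ref{thm-hmx}, the rational sections $\sigma$ of $rK_Y$ with
$\op{div}\sigma+r\Delta\ge0$ define a birational map of $Y$. It remains
to see that each $q^*\sigma$ is a holomorphic section of
$(\Omega^m_X)^{\otimes r}$. This is clear on $X^0$. A prime divisor
$B\subset X\setminus X^0$ dominates some $D_i$, by the choice of $Y$. Its
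multiplicity $e$ in $q^*D_i$ is at least $r_i$. The pullback of a local
generator of $K_Y$ vanishes to order at least $e-1$ along $B$. So
\[
\op{ord}_B q^*\sigma\ \ge\ r(e-1)-er(1-1/r_i)\ =\ r(e/r_i-1)\ \ge\ 0 .
\]
Hartogs' theorem finishes the proof. \hfill$\Box$

\subsection{Volume tools}

Tensors of bounded order can only cut out subvarieties of bounded degree.
We normalize curvature forms by the factor $i/2\pi$, and put
$dd^c=\frac{i}{2\pi}\partial\bar\partial$.

\begin{claim}\label{claim-bezout}
Let $(X,\omega)$ be a compact K\"ahler manifold. Let $c_0\ge1$ be such
that the curvature of $\Omega^1_X$ is at most $c_0\,\omega$ in the sense
of Griffiths. Let $P$ and $m>0$ be as in Theorem~\ref{theo-structure}.
Then the general fiber $G$ of $\sh^P$ satisfies
\[
\deg G\le (m\,r(m)\,c_0)^m\deg X .
\]
\end{claim}
{\bf Proof.} Put $c_1=m\,r(m)\,c_0$. The curvature of
$(\Omega^m_X)^{\otimes r(m)}$ is at most $c_1\omega$. Let $x\in X$ be a
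general point. Among the sections given by Theorem~\ref{theo-structure}
choose $\tau_0,\dots,\tau_m$ such that $\tau_0(x)\ne0$ and the ratios
$\tau_j/\tau_0$, $1\le j\le m$, are the pullbacks of local coordinates
centered at $\sh^P(x)$. The set $\{\tau_1=\dots=\tau_j=0\}$ is smooth of
codimension $j$ at $x$. Let $Z_j$ be its irreducible component through
$x$. Then $Z_0=X$, and $Z_m$ is the fiber $G$ through $x$.

On $\op{res}(Z_{j-1})$ the section $\tau_j$ is not identically zero, and
it vanishes on the strict transform $\widehat Z_j$ of $Z_j$. The
Poincar\'e--Lelong formula and the curvature bound give
\[
c_1\omega+dd^c\log|\tau_j|^2\ \ge\ [\widehat Z_j].
\]
Integrating against $\omega^{\dim Z_j}$ we get
$\deg Z_j\le c_1\deg Z_{j-1}$, and the claim follows. \hfill$\Box$

\subsection{Topological tools}\label{subsec-top}

Let $f:\cX\to S$ be a metrized K\"ahler family. Let $\mathcal C_k$ be the
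Barlet space of nonzero compact $k$-cycles contained in fibers of $f$,
and let $\mathcal U_k\subset\mathcal C_k\times\cX$ be the union of their
supports. We use the following facts.
\begin{description}
\item[(C1)] The set $\mathcal U_k$ is closed analytic and proper over
$\mathcal C_k$. The homology class of a cycle is locally constant on
$\mathcal C_k$. The cycles of degree at most $V$ lying over a compact
subset of $S$ form a compact set \cite{Ba,Fu}.
\item[(C2)] The space $\mathcal C_k$ has a locally finite partition into
connected strata, with analytic closures, over each of which
$\mathcal U_k$ is a topological fiber bundle
\cite[Theorems~2.2, 3.3, 4.14]{Ve}.
\end{description}
So the cycles of degree at most $V$ over a compact set $S_0$ meet only
finitely many strata. Two cycles in the same stratum have homeomorphic
supports, and their inclusions in $\cX$ are homotopic. Finally, the
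degree of a cycle $Z\subset X_t$ is $\langle[\omega_t]^k,[Z]\rangle$,
where $[\omega_t]\in H^2(\cX,\bR)$ is continuous in $t$. By (C1), the
closure of each stratum is therefore proper over $S$.

\bigskip

\noindent
{\bf Proof of Theorem~\ref{theo-topological}.} Only finitely many strata
$T$ contain a $\Gamma$-small submanifold of degree at most $V$ lying over
$S_0$. Let $W_k$ be the union of the supports of all cycles in their
closures $\overline T$. It is closed analytic by Remmert's proper mapping
theorem. We have to show that each irreducible component of a cycle
$Z\in\overline T$ is $\Gamma$-small.

Let $\widetilde\cX\to\cX$ be the covering with group $\Gamma$, and write
$Z=\lim Z_i$ with $Z_i\in T$. The supports $|Z_i|$ are connected, and the
image of $\pi_1(|Z_i|)$ in $\Gamma$ has a finite order $N$ that depends
only on $T$. A connected component $\widetilde Z_i$ of the preimage of
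$|Z_i|$ is therefore compact, of degree at most $N\deg Z_i$. These
degrees are bounded. By Lelong's lower bound for the volume of an
analytic set in a ball, the diameters of the $\widetilde Z_i$ are bounded
as well. After translation by elements of $\Gamma$, all the
$\widetilde Z_i$ lie in one compact set.

By Bishop's theorem a subsequence converges to a compact analytic set,
which maps onto $|Z|$. So each irreducible component of $Z$ is the image
of a compact irreducible subvariety of $\widetilde\cX$, and is
$\Gamma$-small. \hfill$\Box$

\bigskip

\noindent
We also need to know that the abelian part of a fiber group is seen by a
holomorphic map to a torus. For $\Gamma=\pi_1(X)$ and a projective base,
a result of this kind is proved by Jiang and Li \cite[\S\S4--5]{JL} by
means of the decomposition theorem. We give a direct proof in the
generality needed here. It uses the following theorem
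\cite[\S\S1.11--1.13]{Del}: a polarizable real variation of Hodge
structure on a Zariski open subset of a compact K\"ahler manifold has
semisimple monodromy, and its isotypic components are subvariations.

\begin{claim}\label{claim-hodge}
Let $X$ be a compact K\"ahler manifold and $\Gamma$ a quotient of
$\pi_1(X)$ satisfying {\rm(a)}. Let $q:X\dashrightarrow Y$ be an almost
holomorphic fibration with general fiber $G$ of dimension $g>0$ and fiber
group $P$. Let $P_0\subset P$ be a subgroup of finite index which is
normal in $\Gamma$, and let $G'\to G$ be the corresponding finite
covering. Then $\op{Hom}(P_0,\bR)\subset H^1(G',\bR)$ is a Hodge
substructure.
\end{claim}
{\bf Proof.} Fix a K\"ahler form $\omega$ on $X$. Let $X^0\to Y^0$ be a
proper submersion obtained by restricting $q$ to Zariski open sets. Let
$X'\to X$ be the covering with group $\Gamma/P_0$, let $X'^0$ be the
preimage of $X^0$, and let $Y'^0\to Y^0$ be the covering with group
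$\Gamma/P$. Then $q$ lifts to a proper submersion $q':X'^0\to Y'^0$ with
fiber $G'$.

The local system $q'^*R^1q'_*\bR$ is a variation of Hodge structure
polarized by $\omega$. It is equivariant under $\Gamma/P_0$, so it
descends to a variation $\mathbb V$ on $X^0$ with fiber $H^1(G',\bR)$.
Let $U\subset H^1(G',\bR)$ be the subspace fixed by the normal subgroup
$\pi_1(X'^0)\subset\pi_1(X^0)$. On an irreducible summand of $\mathbb V$
this subgroup either acts trivially or has no invariants. So $U$ is a sum
of isotypic components, and hence a Hodge substructure. The classes in
$\op{Hom}(P_0,\bR)$ extend to $X'$, so they lie in $U$. We prove the
reverse inclusion in three steps.

\medskip

\noindent
{\bf Step 1: extending $u\in U$ to $X'^0$.} View $u$ as a section of
$R^1q'_*\bR$. Over a ball in $Y'^0$, represent it by a closed $1$-form
$\alpha$ that is harmonic on every fiber. Such a form is unique up to
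adding $q'^*d\psi$, with $\psi$ a function on the ball. The fiber
integral $q'_*(\alpha\wedge\omega^g)$ is a closed $1$-form, and this
addition changes it by $(\deg G')\,d\psi$. So exactly one choice of
$\alpha$ has vanishing fiber integral. These choices glue to a closed
$1$-form $\tilde u$ on $X'^0$ with
\begin{equation}\label{eq-normal}
q'_*(\tilde u\wedge\omega^g)=0 .
\end{equation}
The map $u\mapsto\tilde u$ is linear and $\Gamma/P_0$-equivariant.

\medskip

\noindent
{\bf Step 2: $\tilde u$ has no periods on meridians.} Let
$\delta:\bD\to X'$ be a small holomorphic disk with
$\delta(\bD^*)\subset X'^0$. Let $\mathcal G^*\to\bD^*$ be the pullback
of $q'$ by $q'\circ\delta$. It is a finite covering of a family of fibers
of $q$. The closure of that family in $X\times\bD$ is analytic, as one
sees on a model of $X$ on which $q$ is holomorphic. Extend the covering
over the normalization of this closure (Grauert--Remmert) and resolve the
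singularities. After shrinking $\bD$ we obtain a K\"ahler manifold
$(\mathcal G,\eta)$, proper over $\bD$, which extends $\mathcal G^*$ and
maps holomorphically to $X$. The section of $\mathcal G^*$ given by
$\delta$ extends over $\bD$ by properness.

Let $\sum m_jB_j$ be the central fiber of $\mathcal G$, which is
connected. Let $\mu_j$ be the period of $\tilde u$ on the meridian of
$B_j$. The Gysin sequence gives $\sum\mu_j[B_j]=0$ in
$H^2(\mathcal G,\bR)$, and also $\sum m_j[B_j]=0$. Intersecting with
$B_i\cdot\eta^{g-1}$ we get
\[
\sum_{j\ne i}m_j\,(B_i\cdot B_j\cdot\eta^{g-1})
\Big(\frac{\mu_j}{m_j}-\frac{\mu_i}{m_i}\Big)=0 .
\]
Here the intersection numbers are nonnegative, and positive when $B_i$
meets $B_j$. Starting from an index where $\mu_i/m_i$ is maximal and
using connectedness, we find that $\mu_j=\mu m_j$ for one constant $\mu$.

Let $\theta$ be the angular form of period one on $\bD^*$. The class of
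$\tilde u-\mu\theta$ has no residues, so it extends to $\mathcal G$. The
preimage $\Sigma\subset\mathcal G$ of a circle around the origin bounds a
compact domain. By Stokes' theorem and (\ref{eq-normal}),
\[
0=\int_\Sigma(\tilde u-\mu\theta)\wedge\omega^g=-\mu\deg G' .
\]
So $\mu=0$, and the class of $\tilde u$ itself extends to $\mathcal G$.
The boundary of $\delta$ bounds the extended section, so the period of
$\tilde u$ on it is zero.

\medskip

\noindent
{\bf Step 3: descending to $\Gamma$.} By equivariance, the forms
$\tilde u$ define a closed $1$-form on $X^0$ with values in the local
system with fiber $U^*$. Its periods define an affine action of
$\pi_1(X^0)$ on $U^*$. In this action a loop $\gamma\in\pi_1(X'^0)$ is
the translation by $u\mapsto\int_\gamma\tilde u$. The meridians of
$X\setminus X^0$ lift to meridians in $X'$, so by Step~2 they act
trivially. The action therefore factors through $\pi_1(X)$. The affine
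group is linear, so by (a) it factors through $\Gamma$. Restricting to
$\pi_1(G')$, we see that every $u\in U$ factors through $P_0$.
\hfill$\Box$

\section{Theorems on generically large fundamental groups}

\subsection{Proof of the main theorem}

Fix a metrized K\"ahler family $f:\cX\to S$ of relative dimension $n$, an
admissible quotient $\Gamma$ of $\pi_1(\cX)$, and a compact set
$S_0\subset S$. By a {\em polycyclic reduction} of $X_t$ we mean a map
$\sh^P$ of $X_t$ for which $P\subset\Gamma$ is normal, virtually
polycyclic, and equal to the fiber group. Its {\em degree} is the degree
of its general fiber. If $P$ is finite, then $\sh^P$ is the Shafarevich
map of $(X_t,\Gamma)$.

Theorem~\ref{theo-structure} will provide polycyclic reductions of
bounded degree. The next claim cuts down their fibers while keeping the
degree under control.

\begin{claim}\label{claim-refine}
For every $V$ there is a $V'$ with the following property. Let
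$t\in S_0$, and let $\sh^P$ be a polycyclic reduction of $X_t$ of degree
at most $V$, with $P$ infinite. Then $X_t$ has a polycyclic reduction of
degree at most $V'$ whose general fiber has smaller dimension.
\end{claim}
{\bf Proof.} Since $P$ is infinite, condition (b) fails, so $\Gamma$
satisfies (a). Let $G$ be a very general fiber of $\sh^P$, and put
$g=\dim G>0$. The cycle $G$ lies in one of finitely many strata of
$\mathcal C_1,\dots,\mathcal C_n$, so it is enough to find $V'$ for those
$G$ that lie in a fixed stratum $T$. Their groups $P=\Gamma_G$ are
conjugate and normal, so $P$ depends only on $T$.

An infinite virtually polycyclic group has a subgroup of finite index
that maps onto $\bZ$. Let $P_0$ be the intersection of the finitely many
subgroups of $P$ of that index. It is characteristic in $P$, and
$\op{Hom}(P_0,\bZ)$ has a basis $u_1,\dots,u_b$ with $b\ge1$. Let
$P_1\subset P_0$ be the common kernel of the $u_i$. Both $P_0$ and $P_1$
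are normal in $\Gamma$.

Let $\cX'\to\cX$ be the covering with group $\Gamma/P_0$, and regard the
$u_i$ as classes in $H^1(\cX',\bZ)$. Lift the homotopies given by (C2) to
$\cX'$. This lets us choose a component $G'$ of the preimage of $G$ whose
class $[G']\in H_{2g}(\cX',\bZ)$ depends, up to sign, only on $T$. For
$I\subset\{1,\dots,b\}$ let $u_I$ be the product of the $u_i$, $i\in I$.
Then the number
\[
V'=\max_{s\in S_0}\ \max_{1\le j\le g,\ |I|=2j}\
\big|\langle u_I\cup[\omega_s]^{g-j},[G']\rangle\big|
\]
(an empty maximum being zero) is finite and depends only on $T$ and
$S_0$.

By Claim~\ref{claim-hodge} there is a quotient torus $A$ of the Albanese
torus of $G'$ whose first integral cohomology has basis $u_1,\dots,u_b$.
The map $a:G'\to A$ induces on fundamental groups the surjection
$\pi_1(G')\to P_0/P_1\cong\bZ^b$. In particular $a$ is not constant. Let
$G'\to B\to A$ be its Stein factorization, and put $j=\dim B\ge1$.

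A holomorphic map from a compact K\"ahler manifold to a torus is constant
if and only if it is trivial on fundamental groups. So an irreducible
subvariety of $G'$ is contracted by $a$ if and only if its image $Z$ in
$G$ satisfies $\Gamma_Z\lesssim P_1$. Let $x\in G$ be very general, and
let $G_1$ be the fiber of $\sh^{P_1}$ through $x$. Let $G'_1$ be the
fiber of $G'\to B$ through a point above $x$. By Theorem~\ref{thm-sh},
$G_1$ is contained in $G$ and contains the image of $G_1'$. A lift of
$G_1$ through the chosen point is contracted by $a$, so it lies in
$G'_1$. Hence $G'_1$ maps onto $G_1$, and $\dim G_1=g-j<g$.

The $j$-th power of a K\"ahler class of $A$ has positive integral over
$B$, and it is a real combination of the $u_I$ with $|I|=2j$. So for some
such $I$ the integer $\nu=\int_Bu_I$ is nonzero. Integration along the
fibers of $G'\to B$ gives
\[
\langle u_I\cup[\omega_t]^{g-j},[G']\rangle=\nu\deg G'_1 .
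\]
Therefore $\deg G_1\le\deg G'_1\le V'$. The fiber group $\Gamma_{G_1}$ is
normal and contained in $P$, and $\sh^{P_1}=\sh^{\Gamma_{G_1}}$. So this
map is the required polycyclic reduction. \hfill$\Box$

\bigskip

\noindent
{\bf Proof of Theorem~\ref{theo-volume}.} For $t\in S_0$ the curvatures
and the total degrees of the manifolds $(X_t,\omega_t)$ are uniformly
bounded. By Theorem~\ref{theo-structure} and Claim~\ref{claim-bezout},
each of them has a polycyclic reduction of degree at most some $V_0$
independent of $t$. (If $m=0$, the fiber is $X_t$ itself.) Apply
Claim~\ref{claim-refine} as long as the fiber group is infinite. The
dimension of the fiber drops each time, so after at most $n$ steps the
fiber group is finite. We have then reached the Shafarevich map of
$(X_t,\Gamma)$. Its degree is bounded by the largest of the constants
$V_0,V_0',V_0'',\dots$ produced in $n$ steps. \hfill$\Box$

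\bigskip

\noindent
{\bf Proof of Theorem~\ref{theo-main}.} The assertion is local on $S$,
and $\pi_1(X_t)$ is an admissible quotient of itself. So we may work with
a metrized family, an admissible $\Gamma$, and $t$ in the interior of a
closed ball $S_0\subset S$. We may also assume $0\le j<n$. Take $V$ from
Theorem~\ref{theo-volume} and the sets $W_k$ from
Theorem~\ref{theo-topological}, and put
\[
W=W_{n-j}\cup\dots\cup W_n .
\]
We claim that, for $t\in S_0$,
\begin{equation}\label{eq-W}
\gamma d(X_t,\Gamma)\le j\quad\Longleftrightarrow\quad X_t\subset W .
\end{equation}
If $\gamma d(X_t,\Gamma)\le j$, the general fibers of the Shafarevich map
are $\Gamma$-small submanifolds of dimension at least $n-j$ and degree at
most $V$. They lie in the closed set $W$, and so $X_t\subset W$.
Conversely, if $X_t\subset W$, then every point of $X_t$ lies on a
$\Gamma$-small subvariety of $X_t$ of dimension at least $n-j$. By
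Theorem~\ref{thm-sh}, $\gamma d(X_t,\Gamma)\le j$.

It remains to see that the right hand side of (\ref{eq-W}) is an analytic
condition on $t$. Choose local coordinates $(x,t)$ on $\cX$ and local
equations for $W$. Since $X_t$ is connected, it lies in $W$ exactly when
all the Taylor coefficients in $x$ of these equations vanish at $t$. The
coefficients are holomorphic functions of $t$. \hfill$\Box$

\bigskip

\noindent
{\bf Proof of Corollary~\ref{cor-open}.} Let $f:\cX\to S$ be a
deformation of the given $n$-dimensional manifold $X_o$. If $S$ is
smooth, the fibers near $o$ are K\"ahler. By Theorem~\ref{theo-main} with
$j=n-1$, the fibers whose fundamental group is not generically large lie
over a closed analytic set, and this set does not contain $o$. If $S$ is
singular, apply this to the pullback of $f$ to a resolution of
$S_{\op{red}}$, and use that the resolution is proper over $S$. For the
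algebraic fundamental group, take for $\Gamma$ the image of $\pi_1(X_o)$
in its profinite completion. \hfill$\Box$

\subsection{Deformations of tori and $\Gamma$-small curves}

Admissibility was used only in Claim~\ref{claim-refine}. Some condition
of this kind is necessary, even for linear groups and even for surfaces.

\begin{prop}
There is a K\"ahler family of two dimensional complex tori over a ball
$S$, and a quotient $\Gamma\cong\bZ$ of its fundamental group, such that
$\gamma d(X_t,\Gamma)$ takes each of the values $1$ and $2$ on a dense
subset of $S$.
\end{prop}
{\bf Proof.} Let $S$ be a ball in the manifold of complex structures
$J_t$ on $\bR^4$, and put $X_t=(\bR^4,J_t)/\bZ^4$. Let
$\Gamma=\bZ^4/\bZ^3$. The hyperplane $\bR^3$ contains exactly one complex
line, $\ell_t=\bR^3\cap J_t\bR^3$.

A curve in $X_t$ is $\Gamma$-small exactly when the subtorus it generates
has its lattice in $\bZ^3$. This subtorus must then be an elliptic curve
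with tangent line $\ell_t$. So $\gamma d(X_t,\Gamma)=1$ if $\ell_t$ is a
rational plane, and $\gamma d(X_t,\Gamma)=2$ otherwise. The stabilizer of
$\bR^3$ in $GL(4,\bR)$ acts on the complex structures, and it acts
transitively on the planes in $\bR^3$. The map $t\mapsto\ell_t$ is
equivariant, and hence open. Both the rational and the irrational planes
are dense, and the proposition follows. \hfill$\Box$

\bigskip

\noindent
In this example $\op{Hom}(\Gamma,\bR)$ is a line in $H^1(X_t,\bR)$, so it
is never a Hodge substructure. This is the behavior that
Claim~\ref{claim-hodge} excludes for the full fundamental group.

\begin{thebibliography}{dOKR}

\bibitem[Ba]{Ba} D.~Barlet, {\em Espace analytique r\'eduit des cycles
analytiques complexes compacts d'un espace analytique complexe de
dimension finie}, Lecture Notes in Math. 482, Springer, 1975, 1--158.

\bibitem[BLR]{BLR} S.~Bosch, W.~L\"utkebohmert, M.~Raynaud, {\em N\'eron
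models}, Springer, 1990.

\bibitem[Ca1]{Ca94} F.~Campana, {\em Remarques sur le rev\^etement
universel des vari\'et\'es k\"ahl\'eriennes compactes}, Bull. Soc. Math.
France 122 (1994), 255--284.

\bibitem[Ca2]{Ca04} F.~Campana, {\em Orbifolds, special varieties and
classification theory}, Ann. Inst. Fourier 54 (2004), 499--630.

\bibitem[CCE]{CCE} F.~Campana, B.~Claudon, P.~Eyssidieux, {\em
Repr\'esentations lin\'eaires des groupes k\"ahl\'eriens: factorisations
et conjecture de Shafarevich lin\'eaire}, Compositio Math. 151 (2015),
351--376.

\bibitem[Cl]{Cl} B.~Claudon, {\em Invariance de la $\Gamma$-dimension
pour certaines familles k\"ahl\'eriennes de dimension $3$}, Math. Z. 266
(2010), 265--284.

\bibitem[Del]{Del} P.~Deligne, {\em Un th\'eor\`eme de finitude pour la
monodromie}, in Discrete groups in geometry and analysis, Progr. Math.
67, Birkh\"auser, 1987, 1--19.

\bibitem[Den]{De} Y.~Deng, {\em Topology, hyperbolicity, and the
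Shafarevich conjecture for complex algebraic varieties},
arXiv:2512.24458.

\bibitem[DMW]{DMW} Y.~Deng, C.~Mese, B.~Wang, {\em Deformation openness
of big fundamental groups and applications}, arXiv:2412.08636.

\bibitem[dOKR]{dOKR} B.~de~Oliveira, L.~Katzarkov, M.~Ramachandran, {\em
Deformations of large fundamental groups}, Geom. Funct. Anal. 12 (2002),
651--668.

\bibitem[Fu]{Fu} A.~Fujiki, {\em Closedness of the Douady spaces of
compact K\"ahler spaces}, Publ. RIMS 14 (1978), 1--52.

\bibitem[HMX]{HMX} C.~Hacon, J.~McKernan, C.~Xu, {\em ACC for log
canonical thresholds}, Ann. of Math. 180 (2014), 523--571.

\bibitem[Hi]{Hi} H.~Hironaka, {\em Flattening theorem in complex-analytic
geometry}, Amer. J. Math. 97 (1975), 503--547.

\bibitem[JL]{JL} T.~Jiang, J.~Li, {\em Projective realizations of
K\"ahler groups}, arXiv:2611.39577.

\bibitem[Ko1]{Ko93} J.~Koll\'ar, {\em Shafarevich maps and plurigenera of
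algebraic varieties}, Invent. Math. 113 (1993), 177--215.

\bibitem[Ko2]{Ko95} J.~Koll\'ar, {\em Shafarevich maps and automorphic
forms}, Princeton University Press, 1995.

\bibitem[KV]{KV} A.~Kresch, A.~Vistoli, {\em On coverings of
Deligne--Mumford stacks and surjectivity of the Brauer map}, Bull. London
Math. Soc. 36 (2004), 188--192.

\bibitem[OA1]{OA1} OpenAI, {\em The abelianity conjecture for special
compact K\"ahler manifolds}, preprint, September 2026,
github.com/openai/math.

\bibitem[OA2]{OA2} OpenAI, {\em A conditional abelianity theorem for
special fourfold pairs with a half-weight divisor}, preprint, October
2026, github.com/openai/math.

\bibitem[Ve]{Ve} J.-L.~Verdier, {\em Stratifications de Whitney et
th\'eor\`eme de Bertini--Sard}, Invent. Math. 36 (1976), 295--312.

\end{thebibliography}

\end{document}
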